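\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dimh}{dim_H}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\title[Random coverings by convex sets]{Random coverings of planar sets by arbitrary convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

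\begin{document}

\begin{abstract}
Consider independent, uniformly distributed translates of open convex sets $g_1,g_2,\ldots$ on the two-dimensional torus. It is classical that a compact set escapes being covered infinitely often if it has positive capacity for the kernel $\exp\sum_n|g_n\cap(g_n+z)|$. We prove the converse, with no assumption on the shapes or the orientations of the sets. This solves the Dvoretzky--Kahane covering problem for convex sets in the plane. We also estimate the probability of non-covering up to constants, and find the Hausdorff dimension of the part that is left over. In higher dimensions, the same results hold for convex tubes of any lengths, widths, and directions.
\end{abstract}
\maketitle

\section{Introduction}

Let $g_1,g_2,\ldots$ be nonempty open convex subsets of $\R^d$, where $d\ge2$, each of diameter at most $\frac12$. Consider their random translates
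\begin{equation}\label{model}
G_n=\omega_n+g_n\qquad(n\ge1)
\end{equation}
on the torus $\T^d=\R^d/\mathbb{Z}^d$, where $\omega_1,\omega_2,\ldots$ are independent and uniformly distributed. We write $v_n=|g_n|$ for the volume of $g_n$.

If $\sum_nv_n=\infty$, then the Borel--Cantelli lemma shows that
\[
\P\{x\in G_n\text{ for infinitely many }n\}=1\qquad\forall x\in\T^d.
\]
Dvoretzky \cite{Dv} discovered, on the circle, that there may still be exceptional points. Thus we are led to the random sets
\[
U=\T^d\setminus\bigcup_{n\ge1}G_n\qquad\text{and}\qquad
\fF=\T^d\setminus\limsup_{n\to\infty}G_n .
\]
The covering problem asks which nonrandom compact sets $K$ meet $\fF$.

There is a natural candidate for the answer. With volumes measured on $\T^d$, put
\[
\xi_n(z)=|g_n\cap(g_n+z)|,\qquad k(z)=\exp\sum_{n\ge1}\xi_n(z),
\]
\[
I(\mu)=\iint k(x-y)\,\mu(\d x)\,\mu(\d y),\qquad
\Cp(K)=\Big[\inf_{\mu\in\mathscr{P}(K)}I(\mu)\Big]^{-1},
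\]
where $\mathscr{P}(K)$ denotes the probability measures on $K$. The second-moment method of Billard \cite{Bi} shows that $K$ meets $\fF$ when $\Cp(K)>0$. Kahane \cite{Ka90} proved the converse on the circle, and in higher dimensions when the $g_n$ are homothetic simplices. For general convex sets the converse has remained open, already in the plane; see \cite{Ka00,AM} for the history.

By John's theorem \cite{Jo}, we may translate $g_n$ so that
\begin{equation}\label{John}
D_n\subset g_n\subset d\,D_n
\end{equation}
for an open ellipsoid $D_n$ centered at the origin. Let $a_{n,1}\ge\cdots\ge a_{n,d}$ be the semi-axes of $D_n$. We assume throughout that there is a number $\kappa\ge1$ such that
\begin{equation}\label{tube}
a_{n,2}\le\kappa\,a_{n,d}\qquad\forall n\ge1.
\end{equation}
\emph{When $d=2$ this is no restriction}, since it always holds with $\kappa=1$. When $d\ge3$ it says that $g_n$ is a tube with a roughly round cross section. Its length, width, and direction are free. Our main result reads as follows.

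\begin{theorem}\label{main}
Suppose that $d=2$, or more generally that \eqref{tube} holds. Then, for every nonempty compact set $K\subset\T^d$:
\begin{enumerate}
\item If $s=\sum_nv_n^2$ is finite, then
\[
\e^{-4s}\Cp(K)\le\P\{U\cap K\ne\varnothing\}\le C\e^{2s}\Cp(K),
\]
where $C$ depends only on $(d,\kappa)$. In particular, $C$ is universal when $d=2$.
\item Whether or not $s$ is finite,
\[
\P\{\fF\cap K\ne\varnothing\}=
\begin{cases}1&\text{if }\Cp(K)>0,\\0&\text{if }\Cp(K)=0.\end{cases}
\]
\item If $\Cp(K)>0$, then almost surely
\[
\dimh(\fF\cap K)=\sup\left\{\alpha\ge0:\ \inf_{\mu\in\mathscr{P}(K)}
\iint\frac{k(x-y)}{|x-y|^\alpha}\,\mu(\d x)\,\mu(\d y)<\infty\right\}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}\label{whole}
The functions $\exp\sum_{n\le N}\xi_n$ are positive definite, so Lebesgue measure minimizes $I$ on $\mathscr{P}(\T^d)$. By Part (2), the whole torus is therefore covered infinitely often if and only if $\int k(z)\,\d z=\infty$.
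\end{remark}

On the circle, the criterion of Remark \ref{whole} is Shepp's theorem \cite{Sh}, and Anttila and Myllyoja \cite{AM} have extended Kahane's theorem to arbitrary laws of the centers. In higher dimensions, partial results go back to El H\'elou \cite{EH}. The closest results that we know of are Kahane's theorem on simplices and the recent theorem of Zhou \cite{Zh}, which proves the criterion of Remark \ref{whole} for Euclidean balls and $K=\T^d$. Both concern dilates of one fixed shape, and Theorem \ref{main} contains both criteria for $d\ge2$. It also applies, for instance, to an arbitrary compact set and to ellipses that grow ever thinner while turning through an arbitrary sequence of directions. Part (1) is an analogue of the theorem of Lyons \cite{Ly} for percolation on trees.

The plan of the proof has parallels in the work of Khoshnevisan and Lee \cite{KL} on the points of slow growth of the stochastic heat equation. Those points obey a constraint at every small scale, as do the points of $\fF$. Khoshnevisan and Lee localize the noise to blocks that match the scale. They rule out exceptional points by a one-point survival estimate for the localized field, produce them by a second moment, and find their dimension by the codimension method of Taylor \cite{Ta}. We follow them in the last step, and we also localize. Here each set is given a random scale and is localized to thin tubes parallel to its own axis. Inside such a tube, all coarser sets act as intervals on a line, whatever their shapes.

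In \cite{KL} the blocks are combined by a union bound, which needs a strict inequality between exponents. To reach an exact criterion we use a change of measure instead. We add extra sets at a rate that is read off from an equilibrium potential, and the cost of doing so is an energy. A point that has already collected potential $w$ then becomes less likely to survive by a factor $\e^{-w}$. The key fact (Lemma \ref{line}) is that a power of this gain is inherited by all such points of a tube at once. So we can multiply the rate by $(1+w)^2$ at no further cost, and the multiplied potential blows up.

We do not settle the problem for all convex sets when $d\ge3$. Flat sets lead to slabs in place of tubes, and we have no analogue of Lemma \ref{line} for slabs.

\begin{conjecture}
Theorem \ref{main} holds in every dimension without \eqref{tube}.
\end{conjecture}

Throughout, $c$ and $C$ denote positive constants that depend only on $(d,\kappa)$ and may change from line to line. We write $B(x,r)$ for a closed ball, and set $\max\varnothing=0$.

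\section{Poissonization}

Most of the work concerns a Poisson version of \eqref{model}. Fix $N\ge1$. For each $i\le N$, place translates of $g_i$ in $\R^d$ at the points of a Poisson process of unit intensity, independently for different $i$. Let $V$ be the set of points that are not covered. Define $I_N$ and $\Cp_N$ as before, using the kernel
\[
k_N(z)=\exp\sum_{i\le N}|g_i\cap(g_i+z)|\qquad(z\in\R^d).
\]

\begin{proposition}\label{Poisson}
For every compact set $K\subset\R^d$,
\[
\P\{V\cap K\ne\varnothing\}\le C\Cp_N(K).
\]
\end{proposition}

This is proved in \S\ref{s:proof}. We first record some geometry. Let $|\cdot|_i$ be the norm with unit ball $D_i$, let $\delta_i=a_{i,d}$, and let $L_i$ be the line spanned by a longest axis of $D_i$. By \eqref{tube},
\begin{equation}\label{norms}
\frac{\dist(z,L_i)}{\kappa\delta_i}\le|z|_i\le\frac{|z|}{\delta_i}\qquad\forall z\in\R^d.
\end{equation}

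\begin{lemma}\label{geom}
For every $i\ge1$:
\begin{enumerate}
\item $|g_i\cap(g_i+z)|\le v_i\exp\{-|z|_i/(2d)\}$ for all $z\in\R^d$.
\item If $A\subset\{y:|y-x|_i\le r\}$ for some $x$, then $|\{p:A\subset p+g_i\}|\ge(1-dr)v_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\ne0$. By \eqref{John}, a chord of $g_i$ parallel to $z$ has length $l\le2d|z|/|z|_i$. It meets its translate by $z$ in a segment of length $(l-|z|)_+\le l\exp\{-|z|_i/(2d)\}$. Integrating over the chords gives (1).

For (2), we may assume that $x=0$ and $r<1$. Convexity gives $A+(1-r)g_i\subset g_i$. So the volume in question is at least $(1-r)^dv_i\ge(1-dr)v_i$.
\end{proof}

The next lemma will carry Proposition \ref{Poisson} over to \eqref{model}. Note that $v_n\le2^{-d}\le\frac14$.

\begin{lemma}\label{dePoisson}
Let $A\subset\T^d$ be compact, and let $G_n'$ be the union of a Poisson number, of mean one, of independent copies of $G_n$. Then
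\[
\P\{A\not\subset G_n\}\le\e^{2v_n^2}\,\P\{A\not\subset G_n'\}.
\]
\end{lemma}

\begin{proof}
We may assume that $A$ contains a point $x$. Put $a=\P\{A\subset G_n\}$, so that $a\le v_n$. If $A\subset G_n'$, then one of two things happens. Either a single copy contains $A$, which has probability at most $a$. Or some copy contains $x$ but not $A$, and the other copies cover the rest of $A$. A fixed nonempty set is covered with probability at most $v_n$. So the Mecke formula \cite[Theorem 4.1]{LP} bounds the probability of the second case by $v_n^2$. Hence
\[
\P\{A\not\subset G_n'\}\ge1-a-v_n^2\ge(1-a)\Big(1-\frac{v_n^2}{1-v_n}\Big)\ge(1-a)\e^{-2v_n^2}.\qedhere
\]
\end{proof}

\section{Localization}\label{s:loc}

We now attach independent marks to the sets of the Poisson model. Put $h_j=4^{-j}$. A translate $G=p+g_i$ is given the following data.

\smallskip
\noindent\emph{A level.} Let $u$ be uniform on $(0,1)$. The level $j(G)$ is the integer $j\ge1$ such that $h_j<u\delta_i\le4h_j$. Thus $h_{j(G)}<\delta_i$, and
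\begin{equation}\label{levels}
\P\{j(G)<j\}=\Big(1-\frac{4h_j}{\delta_i}\Big)_+,\qquad
\P\{j(G)=j\}=\frac{3h_j}{\delta_i}\ \text{ if }4h_j\le\delta_i.
\end{equation}

\noindent\emph{A core.} This is the ellipsoid $G^*=p+\frac12D_i$.

\smallskip
\noindent\emph{A family of tubes.} Tile $L_i^\perp$ by a uniformly shifted grid of cubes of side $h_{j(G)}/\sqrt d$. The tubes of $G$ are the sets $Q+L_i$, where $Q$ is one of these cubes. The axis of $Q+L_i$ is the line parallel to $L_i$ through the center of $Q$.

\smallskip
From now on, the letter $G$ stands for a set together with its marks. The marked sets form a Poisson process $\Pi$, whose intensity we call $\Lambda$.

Let $\pi_G(x)$ be the orthogonal projection of $x$ onto the axis of the tube of $G$ that contains $x$, and define
\[
b_G(x)=B(\pi_G(x),h_{j(G)}).
\]
Since $|x-\pi_G(x)|\le h_{j(G)}/2$, we have
\begin{equation}\label{sandwich}
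B(x,\tfrac12h_{j(G)})\subset b_G(x)\subset B(x,\tfrac32h_{j(G)}).
\end{equation}
Moreover, $x\in G^*$ implies that $B(x,\frac12h_{j(G)})\subset G$, because $h_{j(G)}<\delta_i$. Distinct values of $h_j$ differ by a factor of at least $4$, and therefore
\begin{equation}\label{nested}
j(H)<j(G)\text{ and }x\in H^*\quad\Longrightarrow\quad b_G(x)\subset H\cap b_H(x).
\end{equation}

If $x,y\in G^*$ lie in the same tube of $G$, put
\[
\varphi_G(x,y)=\exp\Lambda\{H:\ j(H)<j(G),\ H\supset b_G(x)\cup b_G(y)\}.
\]
Otherwise put $\varphi_G(x,y)=0$. The localized kernel and its energy are
\[
k_\loc(x,y)=\int\varphi_G(x,y)\,\Lambda(\d G),\qquad
I_\loc(\mu)=\iint k_\loc(x,y)\,\mu(\d x)\,\mu(\d y).
\]
The kernel $k_\loc$ is symmetric and bounded. The main result of this section says that localization loses at most a constant factor of the energy. It is the only place where \eqref{tube} is needed.

\begin{proposition}\label{loc}
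$I_N(\mu)\le1+CI_\loc(\mu)$ for every probability measure $\mu$ on $\R^d$.
\end{proposition}

We need a simple estimate that is uniform over all norms.

\begin{lemma}\label{anynorm}
For every $\varepsilon>0$ there is a number $C(d,\varepsilon)$ such that, for every norm $\|\cdot\|$ and every finite measure $\mu$ on $\R^d$,
\[
\iint\e^{-\|x-y\|/(2d)}\,\mu(\d x)\,\mu(\d y)\le C(d,\varepsilon)\,(\mu\otimes\mu)\{\|x-y\|\le\varepsilon\}.
\]
\end{lemma}

\begin{proof}
By John's theorem and a linear change of variables, we may assume that $|z|\le\|z\|\le\sqrt d\,|z|$. Tile $\R^d$ by cubes $Q$ of side $\varepsilon/d$. The left-hand side is at most
\[
\sum_{Q,Q'}\e^{-\dist(Q,Q')/(2d)}\,\frac{\mu(Q)^2+\mu(Q')^2}{2}\le C(d,\varepsilon)\sum_Q\mu(Q)^2,
\]
and each $Q$ has $\|\cdot\|$-diameter at most $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{loc}]
We expand both kernels and compare them term by term. For a nonempty word $\mathbf{i}=(i_1,\ldots,i_n)$ in the alphabet $\{1,\ldots,N\}$, let
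\[
w(\mathbf{i})=\frac{v_{i_1}\cdots v_{i_n}}{n!},\qquad
\|z\|_{\mathbf{i}}=\sum_{r=1}^n|z|_{i_r},\qquad
\Delta(\mathbf{i})=\sum_{r=1}^n\frac1{\delta_{i_r}}.
\]
Lemma \ref{geom}(1) gives
\begin{equation}\label{upper}
k_N(z)\le1+\sum_{\mathbf{i}}w(\mathbf{i})\,\e^{-\|z\|_{\mathbf{i}}/(2d)}.
\end{equation}

Now fix $x,y$, and let $z=x-y$. If $j(G)=j$, then \eqref{norms} and \eqref{sandwich} place $b_G(x)\cup b_G(y)$ within $|\cdot|_l$-distance $|z|_l+3h_j/(2\delta_l)$ of $x$. By \eqref{levels} and Lemma \ref{geom}(2), the exponent in the definition of $\varphi_G(x,y)$ is at least $\sum_{l\le N}v_l\beta_{l,j}$, where
\[
\beta_{l,j}=\Big(1-d|z|_l-\frac{4dh_j}{\delta_l}\Big)_+.
\]

Suppose that $|z|_i\le\frac14$ and $4h_j\le\delta_i$. The core of $p+g_i$ contains $x$ and $y$ whenever $p\in x+\frac14D_i$, and these $p$ have volume at least $(4d)^{-d}v_i$. At level $j$, the points $x$ and $y$ share a tube with probability at least $1-d\dist(z,L_i)/h_j$. So, by \eqref{norms} and \eqref{levels}, the translates $G$ of $g_i$ of level $j$ with $\varphi_G(x,y)>0$ have $\Lambda$-measure at least $(4d)^{-d}v_i\gamma_{i,j}$, where
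\[
\gamma_{i,j}=3\Big(\frac{h_j}{\delta_i}-d\kappa|z|_i\Big)_+.
\]
Put $\gamma_{i,j}=0$ for all other pairs $(i,j)$. Expanding the exponential and symmetrizing, we obtain
\begin{align*}
k_\loc(x,y)&\ge(4d)^{-d}\sum_{j\ge1}\sum_{i\le N}v_i\gamma_{i,j}\exp\sum_{l\le N}v_l\beta_{l,j}\\
&=(4d)^{-d}\sum_{\mathbf{i}}w(\mathbf{i})\sum_{j\ge1}\sum_{r}\gamma_{i_r,j}\prod_{r'\ne r}\beta_{i_{r'},j}.
\end{align*}

For each word $\mathbf{i}$, keep only the level $j$ that satisfies
\[
\frac1{64d}<h_j\Delta(\mathbf{i})\le\frac1{16d}.
\]
Then $4h_j\le\delta_{i_r}$ for all $r$. If $\|z\|_{\mathbf{i}}\le\varepsilon:=1/(128d^2\kappa)$, then
\[
\prod_{r'\ne r}\beta_{i_{r'},j}\ge1-d\|z\|_{\mathbf{i}}-4dh_j\Delta(\mathbf{i})\ge\frac12,
\]
and
\[
\sum_r\gamma_{i_r,j}\ge3\big(h_j\Delta(\mathbf{i})-d\kappa\|z\|_{\mathbf{i}}\big)\ge\frac3{128d}.
\]
Consequently,
\[
k_\loc(x,y)\ge c\sum_{\mathbf{i}}w(\mathbf{i})\,\1\{\|x-y\|_{\mathbf{i}}\le\varepsilon\}.
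\]
Integrate this and \eqref{upper} against $\mu\otimes\mu$, and apply Lemma \ref{anynorm} to each word.
\end{proof}

\section{Two maximal inequalities}

In this section, $\Pi$ is a Poisson process with a finite intensity $\Lambda$ on an arbitrary measurable space.

The first inequality will be used inside one tube. Suppose that each point $H$ of the space carries, measurably, a possibly empty interval $J(H)\subset\R$. Call $a\in\R$ \emph{open} if no $H\in\Pi$ has $a\in J(H)$. For a finite measure $\nu$ on a finite set $S\subset\R$, define
\[
\rho(a,b)=\exp\Lambda\{H:a,b\in J(H)\},\qquad f(a)=\sum_{b\in S}\rho(a,b)\nu(b).
\]

\begin{lemma}\label{line}
Let $S'\subset S$, and let $A$ be an event such that $\P(A\mid a\text{ is open})\le\theta$ for all $a\in S'$. Then
\[
\E\Big[\1_A\max_{a\in S'\text{ open}}f(a)^2\Big]\le32\sqrt\theta\sum_{a,b\in S}\rho(a,b)\nu(a)\nu(b).
\]
\end{lemma}

The proof iterates Doob's inequality, in the manner of Cairoli \cite{Ca}. Its second step is a form of what are called Solyanik estimates in harmonic analysis \cite{HP}.

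\begin{proof}
Let $\mathscr{L}_a$, $\mathscr{R}_a$, and $\mathscr{J}_a$ be generated by the restrictions of $\Pi$ to those $H$ for which $J(H)$ meets $(-\infty,a]$, $[a,\infty)$, and $\{a\}$, respectively. Then $\mathscr{L}_a$ increases with $a$, and $\mathscr{R}_a$ decreases. An interval meets both half-lines exactly when it contains $a$. Since $\Pi$ is independent on disjoint sets,
\begin{equation}\label{commute}
\E(X\mid\mathscr{J}_a)=\E\big(\E(X\mid\mathscr{R}_a)\mid\mathscr{L}_a\big)
\end{equation}
for every integrable $X$.

\smallskip
\noindent\emph{Step 1.} Let $M=\sum_{b\in S}\nu(b)\1\{b\text{ is open}\}/\P\{b\text{ is open}\}$. We have
\[
\P\{a\text{ and }b\text{ are open}\}=\rho(a,b)\,\P\{a\text{ is open}\}\,\P\{b\text{ is open}\}.
\]
Hence $\E(M^2)=\sum_{a,b}\rho(a,b)\nu(a)\nu(b)$, and $\E(M\mid\mathscr{J}_a)=f(a)$ when $a$ is open. By \eqref{commute}, $\E(M\mid\mathscr{J}_a)\le\E(M^*\mid\mathscr{L}_a)$, where $M^*=\max_{b\in S}\E(M\mid\mathscr{R}_b)$. Two applications of Doob's $L^2$ inequality give
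\begin{equation}\label{strong}
\E\Big[\max_{a\in S\text{ open}}f(a)^2\Big]\le16\,\E(M^2).
\end{equation}

\noindent\emph{Step 2.} Let $S''\subset S'$, and let $O$ be the event that some point of $S''$ is open. We claim that
\begin{equation}\label{Solyanik}
\P(A\cap O)\le2\sqrt\theta\,\P(O).
\end{equation}
We may assume that $0<\theta<1$. Put $X=\1_{O\setminus A}$ and
\[
O'=\Big\{\max_{b\in S}\E(X\mid\mathscr{R}_b)\ge1-\sqrt\theta\Big\}.
\]
Off $O'$ we have $\E(1-X\mid\mathscr{R}_a)>\sqrt\theta$ for every $a\in S$. So, on the event that $a\in S''$ is open, \eqref{commute} yields
\[
1-\P(O'\mid\mathscr{L}_a)\le\frac{\E(1-X\mid\mathscr{J}_a)}{\sqrt\theta}=\frac{\P(A\mid a\text{ is open})}{\sqrt\theta}\le\sqrt\theta.
\]
Thus $\max_{a\in S}\P(O'\mid\mathscr{L}_a)\ge1-\sqrt\theta$ on $O$. Two applications of Doob's weak inequality give
\[
\P(O)\le\frac{\P(O')}{1-\sqrt\theta}\le\frac{\P(O\setminus A)}{(1-\sqrt\theta)^2},
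\]
and \eqref{Solyanik} follows.

Finally, apply \eqref{Solyanik} to $S''=\{a\in S':f(a)^2>t\}$, integrate over $t>0$, and use \eqref{strong}.
\end{proof}

The second inequality will be used within one level. It is a standard consequence of the theory of Vapnik--Chervonenkis (VC) classes.

\begin{lemma}\label{VC}
Suppose that each point $G$ carries, measurably, an open ellipsoid $G^*\subset\R^d$. Then, for all $m\in L^2(\Lambda)$ and all finite $K\subset\R^d$,
\[
\E\max_{x\in K}\Big|\int\1\{x\in G^*\}\,m_G\,(\Lambda-\Pi)(\d G)\Big|^2\le C\int m_G^2\,\Lambda(\d G).
\]
\end{lemma}

\begin{proof}
Write $G^*=\{x:q_G(x)<0\}$ for a quadratic polynomial $q_G$. As $x$ varies, the functions $G\mapsto q_G(x)$ stay in a vector space of dimension at most $(d+1)(d+2)/2$. So the sets $\{G:x\in G^*\}$ form a VC class whose index is bounded in terms of $d$. Dudley's entropy bound for such classes \cite[\S2.6 and Theorem 2.14.1]{VW} states that, for fixed points $G_r$ and independent random signs $\epsilon_r$,
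\[
\E\max_{x\in K}\Big|\sum_r\epsilon_r\,m_{G_r}\1\{x\in G_r^*\}\Big|^2\le C\sum_rm_{G_r}^2.
\]
By Jensen's inequality, we may replace $\Lambda-\Pi$ in the lemma by $\Pi'-\Pi$, where $\Pi'$ is an independent copy of $\Pi$. The latter is a Poisson process of intensity $2\Lambda$ with independent random signs. Condition on its points and apply the last display.
\end{proof}

\section{Proof of Proposition \ref{Poisson}}\label{s:proof}

The proof has five steps. In the first four, $K$ is finite. Then only the marked sets that meet $K$ play a role, and we restrict $\Pi$ and $\Lambda$ to them. This makes $\Lambda$ finite, and does not change $k_\loc$ on $K\times K$. Let $\Lambda_j$ and $\Pi_j$ be the restrictions to level $j$, and let $\mathscr{F}_j$ be generated by $\Pi_1,\ldots,\Pi_j$.

\medskip
\noindent\emph{Step 1: The weights.} We may assume that $\Cp_N(K)\le\frac12$. Let $\mu$ minimize $I_\loc$ over $\mathscr{P}(K)$. By Proposition \ref{loc}, $I_\loc(\mu)\ge c/\Cp_N(K)$. Moving a little mass to a point $x\in K$ cannot lower the energy, so $\sum_yk_\loc(x,y)\mu(y)\ge I_\loc(\mu)$. Thus $\nu=3\mu/I_\loc(\mu)$ satisfies
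\begin{equation}\label{nu}
\sum_{y\in K}k_\loc(x,y)\nu(y)\ge3\quad\forall x\in K,\qquad I_\loc(\nu)\le C\Cp_N(K).
\end{equation}
For $x\in K$, define the nonrandom quantities
\[
f_G(x)=\sum_{y\in K}\varphi_G(x,y)\nu(y),\qquad p_j(x)=\int f_G(x)\,\Lambda_j(\d G),
\]
and
\[
W_0(x)=0,\qquad W_j(x)=W_{j-1}(x)+(1+W_{j-1}(x))^2p_j(x).
\]
If $W_j-W_{j-1}\le1$, then $1+W_j\le2(1+W_{j-1})$, and hence
\[
p_j=\frac{W_j-W_{j-1}}{(1+W_{j-1})^2}\le\frac2{1+W_{j-1}}-\frac2{1+W_j}.
\]
This cannot hold for all $j$, because $\sum_jp_j(x)\ge3$ by \eqref{nu}. Since $K$ is finite, there is an integer $n$ such that
\begin{equation}\label{blowup}
\max_{j\le n}\,[W_j(x)-W_{j-1}(x)]>1\qquad\forall x\in K.
\end{equation}

Say that $x$ is \emph{$G$-open} if no $H\in\Pi$ with $j(H)<j(G)$ contains $b_G(x)$. For $G$ of level $j$, set
\[
m_G=\max\big\{(1+W_{j-1}(x))^2f_G(x):\ x\in K\cap G^*\text{ is $G$-open}\big\}.
\]
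These weights are $\mathscr{F}_{j-1}$-measurable, and they are bounded on each level. Note that
\begin{equation}\label{collect}
\int\1\{x\in G^*\}\,m_G\,\Lambda_j(\d G)\ge W_j(x)-W_{j-1}(x)
\end{equation}
whenever $x\in K$ is $G$-open for all $G$ of level $j$ with $x\in G^*$.

\medskip
\noindent\emph{Step 2: A change of measure.} Let $Z_0=1$ and
\[
Z_j=Z_{j-1}\exp\Big(-\int m_G\,\Lambda_j(\d G)\Big)\prod_{G\in\Pi_j}(1+m_G).
\]
This is the likelihood ratio for raising the intensity by the factor $1+m_G$. In particular, it is a martingale of mean one. Define
\[
\tau=\min\{j:Z_j<\tfrac12\},\qquad\sigma_j=\int m_G^2\,\Lambda_j(\d G),\qquad
\Sigma=\sum_{j\le n}\E(\sigma_j\1_{\{\tau\ge j\}}).
\]
We claim that
\begin{equation}\label{hitSigma}
\P\{V\cap K\ne\varnothing\}\le C\Sigma.
\end{equation}

Indeed,
\[
\E\big(\log(Z_j/Z_{j-1})\mid\mathscr{F}_{j-1}\big)=\int[\log(1+m_G)-m_G]\,\Lambda_j(\d G)\ge-\tfrac12\sigma_j.
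\]
By optional stopping, $\E(Z_{\tau\wedge n}-1-\log Z_{\tau\wedge n})\le\frac12\Sigma$. The function $t-1-\log t$ is nonnegative, and it exceeds $\frac16$ for $t<\frac12$. Therefore, $\P\{\tau\le n\}\le3\Sigma$.

Next, let $B_j$ be the event that
\[
\max_{x\in K}\int\1\{x\in G^*\}\,m_G\,(\Lambda_j-\Pi_j)(\d G)>1.
\]
Lemma \ref{VC} gives $\P(B_j\mid\mathscr{F}_{j-1})\le C\sigma_j$. A point $x\in V\cap K$ lies in the core of no set of $\Pi$. It is also $G$-open for every $G$, since $x\in b_G(x)$. So \eqref{blowup} and \eqref{collect} show that, if $V\cap K\ne\varnothing$, then $B_j$ occurs for some $j\le n$. Because $\{\tau\ge j\}\in\mathscr{F}_{j-1}$,
\[
\P\{V\cap K\ne\varnothing\}\le\P\{\tau\le n\}+\sum_{j\le n}\P(B_j\cap\{\tau\ge j\})\le C\Sigma.
\]

\medskip
\noindent\emph{Step 3: A one-point estimate.} Fix $G$ of level $j$, and $x\in K\cap G^*$. We claim that
\begin{equation}\label{onepoint}
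\P(\tau\ge j\mid x\text{ is $G$-open})\le2\e^{-W_{j-1}(x)}.
\end{equation}
Let $\mathscr{H}$ be the family of all marked sets of level less than $j$ that contain $b_G(x)$. The conditioning in \eqref{onepoint} says that $\Pi(\mathscr{H})=0$. Under the conditional law $\P'$, the process $\Pi$ is thus Poisson with intensity $\Lambda$ restricted to the complement of $\mathscr{H}$. It follows that, for $l<j$,
\[
\E'(Z_l/Z_{l-1}\mid\mathscr{F}_{l-1})=\exp\Big(-\int_{\mathscr{H}}m_H\,\Lambda_l(\d H)\Big).
\]
Let $H$ have level $l$ and satisfy $x\in H^*$. By \eqref{nested}, $H\in\mathscr{H}$. Also by \eqref{nested}, every set of level less than $l$ that contains $b_H(x)$ belongs to $\mathscr{H}$. So $x$ is $H$-open under $\P'$. By \eqref{collect}, the last integral is therefore at least $W_l(x)-W_{l-1}(x)$. Iterating, we find that $\E'(Z_{j-1})\le\exp\{-W_{j-1}(x)\}$. Since $Z_{j-1}\ge\frac12$ on $\{\tau\ge j\}$, Markov's inequality proves \eqref{onepoint}.

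\medskip
\noindent\emph{Step 4: Summing over the tubes.} Fix $G$ of level $j$ and one of its tubes $T$. Put $K_T=K\cap G^*\cap T$, and identify the axis of $T$ with $\R$. To each $H$ with $j(H)<j$ attach the set
\[
J(H)=\{a\text{ on the axis}:\ B(a,h_j)\subset H\},
\]
and let $J(H)=\varnothing$ for all other $H$. Because $H$ is convex, $J(H)$ is an interval.

We are now in the setting of Lemma \ref{line}, with $S=\pi_G(K_T)$ and with the image under $\pi_G$ of the restriction of $\nu$ to $K_T$. Indeed, $x\in K_T$ is $G$-open exactly when $\pi_G(x)$ is open. Moreover, for $x,y\in K_T$,
\[
\varphi_G(x,y)=\rho(\pi_G(x),\pi_G(y)),\qquad f_G(x)=f(\pi_G(x)).
\]
For each integer $w\ge0$, apply that lemma with $A=\{\tau\ge j\}$ and
\[
S'=\{\pi_G(x):\ x\in K_T,\ w\le W_{j-1}(x)<w+1\}.
\]
By \eqref{onepoint}, we may take $\theta=2\e^{-w}$. Summing over $w$ and $T$, we get
\begin{align*}
\E(m_G^2\1_{\{\tau\ge j\}})&\le\sum_T\sum_{w=0}^\infty(2+w)^4\cdot32\sqrt{2\e^{-w}}\sum_{x,y\in K_T}\varphi_G(x,y)\nu(x)\nu(y)\\
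&\le C\sum_{x,y\in K}\varphi_G(x,y)\nu(x)\nu(y).
\end{align*}
Integrate against $\Lambda_j$ and sum over $j\le n$. The result is $\Sigma\le CI_\loc(\nu)$. Together with \eqref{nu} and \eqref{hitSigma}, this proves the proposition for finite $K$.

\medskip
\noindent\emph{Step 5: Compact sets.} Let $K$ be compact and let $\eta\in(0,1)$. Choose a finite set $K'\subset K$ that comes within $\eta\min_{i\le N}\delta_i$ of every point of $K$. Replace each $g_i$ by $(1-\eta)g_i$, keeping the same Poisson points. This preserves \eqref{John} and \eqref{tube}. Since $(1-\eta)g_i+B(0,\eta\delta_i)\subset g_i$, the event $V\cap K\ne\varnothing$ implies that the smaller sets fail to cover $K'$. Their kernel is at least $k_N\exp\{-2d\eta\sum_{i\le N}v_i\}$. The finite case therefore gives
\[
\P\{V\cap K\ne\varnothing\}\le C\exp\Big(2d\eta\sum_{i\le N}v_i\Big)\Cp_N(K).
\]
Let $\eta\downarrow0$ to finish.\qed

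\section{Proof of Theorem \ref{main}, Part (1)}

We return to the torus, where $k_N$, $I_N$, and $\Cp_N$ are defined through $\xi_1,\ldots,\xi_N$. Let $U_N$ be the complement of $G_1\cup\cdots\cup G_N$. By compactness,
\[
\P\{U\cap K\ne\varnothing\}=\lim_{N\to\infty}\P\{U_N\cap K\ne\varnothing\}.
\]

\subsection{Lower bound}
This is Billard's argument. For $\mu\in\mathscr{P}(K)$, the random variable $M=\mu(U_N)/\prod_{n\le N}(1-v_n)$ has mean one. Since $\xi_n\le v_n\le\frac14$,
\[
\frac{\P\{x\notin G_n,\ y\notin G_n\}}{(1-v_n)^2}\le1+\frac{\xi_n(x-y)}{(1-v_n)^2}\le\exp\{\xi_n(x-y)+4v_n^2\}.
\]
Thus $\E(M^2)\le\e^{4s}I(\mu)$, and the Cauchy--Schwarz inequality gives $\P\{M>0\}\ge\e^{-4s}/I(\mu)$. Let $N\to\infty$ and optimize over $\mu$.

\subsection{Upper bound}
Replace $G_1,\ldots,G_N$ by the sets $G_1',\ldots,G_N'$ of Lemma \ref{dePoisson}, one at a time, conditioning on the others. This gives
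\[
\P\{U_N\cap K\ne\varnothing\}\le\e^{2s}\,\P\{K\not\subset G_1'\cup\cdots\cup G_N'\}.
\]
Cover $\T^d$ by $2^d$ closed cubes of side $\frac12$. Each $g_n$ is open and has diameter at most $\frac12$, so at most one lift to $\R^d$ of a translate of $g_n$ meets a given cube. Inside a cube, the sets $G_n'$ and the kernel $k_N$ therefore agree with their Euclidean counterparts. Applying Proposition \ref{Poisson} to the part of $K$ in each cube, we obtain
\[
\P\{U_N\cap K\ne\varnothing\}\le C\e^{2s}\Cp_N(K).
\]
It remains to show that $\lim_N\Cp_N(K)\le\Cp(K)$. Let $\mu_N$ minimize $I_N$ over $\mathscr{P}(K)$, and let $\mu$ be a weak subsequential limit. The kernels $k_n$ are continuous and increase to $k$. Hence $I_n(\mu)\le\lim_NI_N(\mu_N)$ for every $n$, and so $I(\mu)\le\lim_N1/\Cp_N(K)$.\qed

\section{Proof of Theorem \ref{main}, Part (2)}

Let $U^{(m)}$ be the complement of $\bigcup_{n\ge m}G_n$. These compact sets increase to $\fF$. So $\{\fF\cap K\ne\varnothing\}$ is a tail event, and its probability is zero or one.

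Suppose first that $s<\infty$. If $\Cp(K)>0$, then this probability is positive by Part (1), and hence is one. If $\Cp(K)=0$, apply Part (1) to the sequence $(g_n)_{n\ge m}$. Its kernel is within a constant factor of $k$. So $U^{(m)}\cap K=\varnothing$ a.s.\ for every $m$.

Now suppose that $s=\infty$. We show that $\fF=\varnothing$ a.s.\ and that $\Cp(K)=0$. Define
\[
t_m(\varepsilon)=\sum_{n\ge m}v_n\1\{v_n\ge\varepsilon\}.
\]
Since $\int_0^1t_m(\varepsilon)\,\d\varepsilon=\sum_{n\ge m}v_n^2=\infty$, we have
\begin{equation}\label{large}
\limsup_{\varepsilon\downarrow0}\frac{t_m(\varepsilon)}{\log(1/\varepsilon)}=\infty.
\end{equation}
By \eqref{John}, $\delta_n\ge cv_n$. Lemma \ref{geom}(2) then yields $c_0>0$ with the following property. Whenever $v_n\ge\varepsilon$, a given ball of radius $c_0\varepsilon$ lies in $G_n$ with probability at least $v_n/2$. In particular, $\xi_n(z)\ge v_n/2$ for $|z|\le c_0\varepsilon$. Partition $\T^d$ into at most $C\varepsilon^{-d}$ cubes $Q$ of diameter at most $c_0\varepsilon$. Then
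\[
\P\{U^{(m)}\ne\varnothing\}\le C\varepsilon^{-d}\e^{-t_m(\varepsilon)/2},
\]
and, for every $\mu\in\mathscr{P}(K)$,
\[
I(\mu)\ge\e^{t_1(\varepsilon)/2}\sum_Q\mu(Q)^2\ge c\,\varepsilon^d\e^{t_1(\varepsilon)/2}.
\]
Both assertions follow from \eqref{large}.\qed

\section{Proof of Theorem \ref{main}, Part (3)}

We test $\fF\cap K$ against an independent random set, as in \cite{Ta,KL}. Since $\Cp(K)>0$, the previous section shows that $s<\infty$. Let $\alpha_*$ denote the supremum in Part (3).

Fix $\alpha>0$. Consider an independent covering by open balls of radii $r_n$ and volumes $u_n=\alpha/(d(n+n_0))$, where $n_0$ is so large that $r_1\le\frac14$. Let $U'$ be its uncovered set and $k'$ its kernel. By Lemma \ref{geom}(2),
\[
\sum_{n:\,r_n>|z|}u_n\Big(1-\frac{d|z|}{r_n}\Big)\le\log k'(z)\le\sum_{n:\,r_n>|z|/2}u_n.
\]
Because $r_n$ is of order $n^{-1/d}$, both sides equal $\alpha\log(1/|z|)+O(1)$. Thus $k'(z)$ is comparable to $|z|^{-\alpha}$. By Part (1), $U'$ meets a nonrandom compact set $A$ with positive probability if and only if $A$ has positive capacity for $|z|^{-\alpha}$. Frostman's theorem \cite{Fa} now gives
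\begin{equation}\label{codim}
\P\{U'\cap A\ne\varnothing\}\begin{cases}>0&\text{if }\dimh A>\alpha,\\=0&\text{if }\dimh A<\alpha.\end{cases}
\end{equation}

Merge the balls with the sequence $(g_n)_{n\ge m}$. The merged sequence satisfies \eqref{tube}, and its volumes are square summable. Its uncovered set is $U^{(m)}\cap U'$, and its kernel is comparable to $k(z)|z|^{-\alpha}$. So Part (1) gives
\[
\P\{U^{(m)}\cap U'\cap K\ne\varnothing\}\begin{cases}>0&\text{if }\alpha<\alpha_*,\\=0&\text{if }\alpha>\alpha_*.\end{cases}
\]
Condition on $U^{(m)}$, and use \eqref{codim} with $A=U^{(m)}\cap K$. If $\alpha>\alpha_*$, then $\dimh(U^{(m)}\cap K)\le\alpha$ a.s.\ for every $m$. If $\alpha<\alpha_*$, then $\dimh(U^{(m)}\cap K)\ge\alpha$ with positive probability. Finally,
\[
\dimh(\fF\cap K)=\lim_{m\to\infty}\dimh(U^{(m)}\cap K)
\]
is a tail random variable, so it is a.s.\ constant. By the above, that constant is $\alpha_*$.\qed

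\end{document}
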